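\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\advance\textwidth 24mm \advance\oddsidemargin -12mm

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\qi}{{\bf i}}
\newcommand{\qj}{{\bf j}}
\newcommand{\qk}{{\bf k}}
\newcommand{\Id}{{\bf 1}}
\newcommand{\I}{{\rm I}}
\newcommand{\II}{{\rm II}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{Embedded Bonnet pairs in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.} We construct embedded Bonnet pairs (non-congruent isometric embeddings with the same non-constant mean curvature) of closed surfaces of every genus $g\ge1$ in the three-sphere. In genus one they are obtained by a nonlinear superposition of two closed spherical curves. This gives real analytic tori, arbitrarily close to the Clifford torus, which are not congruent even as subsets of the sphere. In higher genus the pairs are smooth perturbations of the Lawson surfaces, and their two members are related by an intrinsic reflection.}

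\section{Introduction}

The subject of this paper is the {\em global Bonnet problem}: is a closed surface determined by its metric and its mean curvature? Two non-congruent immersions which share these data form a {\em Bonnet pair}. Lawson and Tribuzy \cite{LT} proved that, for a closed surface in a three-dimensional space form, a metric and a non-constant mean curvature function admit at most two immersions, and at most one if the genus is zero. Their theorem leaves open in which genera pairs exist, and whether they can be embedded.

In $\R^3$, Bonnet pairs are described locally in terms of isothermic surfaces \cite{KPP,Bo}, and for a long time only uniqueness results were known in the compact case, see \cite{JMN}. The first compact pairs, which are immersed tori, were found by Bobenko, Hoffmann and Sageman-Furnas \cite{BHS}. The case of higher genus is recorded as open in \cite[Remark 18]{SV}. In $S^3$, Springborn \cite{Sp} found compact Bonnet pairs among helicoidal tori. The mate of a helicoidal surface comes from an intrinsic reflection which does not extend to the ambient space (cf.\ \cite{GMM}), so the two images are congruent. As far as we know, the literature contains no compact Bonnet pair of genus $g\ge2$ in any space form, and no compact embedded pair with non-congruent images.

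We construct both in $S^3$, working directly with the Gauss--Codazzi equations. The Codazzi equations of a Bonnet pair are those of an isothermic net. They are linear, and they have two distinguished solutions, which correspond to the net and to its {\em Christoffel dual}. In the sphere these two solutions enter the Gauss equation symmetrically, and mixing them produces a spectral parameter.

Linear systems of this type are known for isothermic surfaces \cite{CGS} and for Euclidean Bonnet pairs \cite{Bo}. We solve ours by the dressing method \cite{ZS}, in a form modelled on the nonlinear d'Alembert formula of Krichever and Toda \cite{Kr,T}. The new point is that both factors can be chosen periodic, so that the surfaces close up automatically. In higher genus we use the nullity theorem of Kapouleas and Wiygul \cite{KW}, and we close the surfaces by adjusting the angles between mirrors, as in \cite{KPS}. The main results are the following.
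\begin{itemize}
\item Any two analytic closed curves on $S^2$ which are close to a great circle and bisect the area generate two isometric embedded tori in $S^3$ with the same mean curvature (Theorem \ref{th:tori}).
\item Among these there are real analytic embedded Bonnet pairs whose two members are not congruent as subsets of $S^3$ (Theorem \ref{th:images}).
\item Embedded Bonnet pairs exist in $S^3$ for every genus $g\ge2$ (Theorem \ref{th:genus}). Thus a closed oriented surface admits an embedded Bonnet pair in $S^3$ if and only if its genus is positive.
\end{itemize}
The pairs of genus $g\ge2$ are smooth but not analytic, and, like the helicoidal ones, they have congruent images. We do not know whether either feature can be avoided. We make no claim about Euclidean space.

\section{Bonnet pairs and their linear system}

\subsection{Definition and Gauss--Codazzi equations}

The second fundamental form $\II$ and the mean curvature $H$ refer to the normal determined by the orientations of the surface and of the unit sphere $S^3$. Composing an immersion with a reflection of $S^3$ changes the sign of $\II$.

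\begin{dfn}[Bonnet pair]
Two immersions $f_\pm:M\to S^3$ of a closed connected oriented surface form a {\em Bonnet pair}, if they induce the same metric and the same non-constant mean curvature, and there is no $R\in O(4)$ with $f_-=R\circ f_+$. The pair is {\em embedded}, if both maps are embeddings.
\end{dfn}

The difference of the Hopf differentials of a pair is holomorphic \cite{LT}. In a coordinate $x+iy$ which makes it constant, the fundamental forms become
\begin{equation}\label{eq:forms}
\I=e^{2u}(dx^2+dy^2),\qquad \II_\pm=e^u(a\,dx^2+b\,dy^2)\pm2s\,dx\,dy,
\end{equation}
with a constant $s>0$. Both have the mean curvature $H=\frac12e^{-u}(a+b)$. If $H\not\equiv0$, then $\II_-\ne\pm\II_+$, so that the corresponding immersions are not congruent. For either sign in (\ref{eq:forms}), the Codazzi and the Gauss equations read
\begin{gather}
a_y=u_yb,\qquad b_x=u_xa,\label{eq:Cod}\\
u_{xx}+u_{yy}+ab+e^{2u}-s^2e^{-2u}=0.\label{eq:Gauss}
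\end{gather}
Until Sect.~\ref{sect:genus} we take $s=1$.

Regard $S^3$ as the group of unit quaternions. For $\mu,\nu=\pm$ set
\[
2A_{\mu\nu}=\omega+\mu e^{-u}(\qi\,dx-\qj\,dy)+\nu e^u(\qi\,dx+\qj\,dy),
\]
where $\omega=\qi\,b\,dy-\qj\,a\,dx+\qk(u_xdy-u_ydx)$.

\begin{lem}[Quaternionic frames]\label{lem:frames}
If $(u,a,b)$ solves (\ref{eq:Cod}), (\ref{eq:Gauss}) on $\R^2$, then there are maps $\Phi_{\mu\nu}:\R^2\to S^3$ with $d\Phi_{\mu\nu}=\Phi_{\mu\nu}A_{\mu\nu}$ and $\Phi_{\mu\nu}(0)=1$. The maps $f_\mu=\Phi_{\mu+}\Phi_{\mu-}^{-1}$ are immersions with the fundamental forms (\ref{eq:forms}).
\end{lem}
{\bf Proof.} The $\qi$-, $\qj$- and $\qk$-components of $dA_{\mu\nu}+A_{\mu\nu}\wedge A_{\mu\nu}=0$ are the three equations (\ref{eq:Cod}), (\ref{eq:Gauss}). With $N_\mu=\Phi_{\mu+}\qk\,\Phi_{\mu-}^{-1}$ one finds
\begin{align*}
\Phi_{\mu+}^{-1}\,df_\mu\,\Phi_{\mu-}&=e^u(\qi\,dx+\qj\,dy),\\
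\Phi_{\mu+}^{-1}\,dN_\mu\,\Phi_{\mu-}&=-\qi(a\,dx+\mu e^{-u}dy)-\qj(b\,dy+\mu e^{-u}dx),
\end{align*}
which gives (\ref{eq:forms}). $\Box$
\smallskip

The zero solution yields $\Phi_{\pm\pm}=e^{\pm\qi x}$ and $\Phi_{\mp\pm}=e^{\pm\qj y}$. Then $f_+=e^{\qi x}e^{\qj y}$ and $f_-=e^{\qj y}e^{\qi x}$ are Clifford tori. They embed the quotient of $\R^2$ by the lattice spanned by $(\pi,\pi)$ and $(\pi,-\pi)$.

\subsection{Duality and the spectral parameter}

For any $u$, eqs.\ (\ref{eq:Cod}) have the solutions $(e^u,e^u)$ and $(e^{-u},-e^{-u})$. These are the Lam\'e coefficients of an isothermic net and of its Christoffel dual. Their half-sum and half-difference, $(\cosh u,\sinh u)$ and $(\sinh u,\cosh u)$, have the same product of components, so they can enter the Gauss equation with any two weights of a fixed sum.

Accordingly, let $e_1,\dots,e_5$ be the standard basis of ${\mathbb C}^5$, and for $t\in{\mathbb C}$ put
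\[
G={\rm diag}(1,1,1,2-t,2+t),\qquad \langle v,w\rangle=v^TGw,\qquad v\wedge w=(vw^T-wv^T)G.
\]
We call a matrix $W$ {\em orthogonal} if $W^TGW=G$, and {\em skew} if $W^TG+GW=0$. Consider the linear system
\begin{equation}\label{eq:lin}
\Psi_x=U\Psi,\quad \Psi_y=V\Psi,\qquad U=v_1\wedge e_1,\quad V=v_2\wedge e_2,
\end{equation}
where, with some functions $p,r,a,b,u$ of $(x,y)$,
\begin{equation}\label{eq:v}
\begin{aligned}
v_1&=pe_2+ae_3+\cosh u\;e_4+\sinh u\;e_5,\\
v_2&=re_1+be_3+\sinh u\;e_4+\cosh u\;e_5.
\end{aligned}
\end{equation}

\begin{lem}[Zero curvature representation]\label{lem:Lax}
System (\ref{eq:lin}) is compatible for all $t$, if and only if $p=u_y$, $r=u_x$, and $(u,a,b)$ solves (\ref{eq:Cod}), (\ref{eq:Gauss}).
\end{lem}
{\bf Proof.} We have $[U,V]=(Uv_2)\wedge e_2+v_2\wedge(Ue_2)$ and $\langle v_1,v_2\rangle=ab+2\sinh2u$. Hence
\[
U_y-V_x+[U,V]=(v_{1,y}-pv_2)\wedge e_1-(v_{2,x}-rv_1)\wedge e_2-(ab+2\sinh2u)\,e_1\wedge e_2.
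\]
The coefficients of $e_5\wedge e_1$ and $e_4\wedge e_2$ vanish exactly when $p=u_y$ and $r=u_x$. The remaining ones then give (\ref{eq:Cod}), (\ref{eq:Gauss}). $\Box$

\begin{lem}[Closing condition]\label{lem:closing}
Let a solution of (\ref{eq:Cod}), (\ref{eq:Gauss}) have the periods $(X,0)$ and $(0,Y)$. Suppose that all solutions of (\ref{eq:lin}) have these periods modulo $e_5$ at $t=-2$, and modulo $e_4$ at $t=2$. Then each period multiplies each $\Phi_{\mu\nu}$ by $\pm1$.
\end{lem}
{\bf Proof.} At $t=-2$ the first four components of $\Psi$ satisfy a closed system:
\[
\begin{array}{ll}
\Psi_{1,x}=-u_y\Psi_2-a\Psi_3-4\cosh u\,\Psi_4,\quad & (\Psi_2,\Psi_3,\Psi_4)_x=(u_y,a,\cosh u)\Psi_1,\\
\Psi_{2,y}=-u_x\Psi_1-b\Psi_3-4\sinh u\,\Psi_4, & (\Psi_1,\Psi_3,\Psi_4)_y=(u_x,b,\sinh u)\Psi_2.
\end{array}
\]
For $q=2\Psi_4+\Psi_1\qi+\Psi_2\qj-\Psi_3\qk$ it reads $dq=-A_{++}q+qA_{--}$. Its solutions are $q=\Phi_{++}^{-1}c\,\Phi_{--}$ with arbitrary constant quaternions $c$. A period multiplies $\Phi_{\mu\nu}$ from the left by a constant $T_{\mu\nu}$, and the hypothesis says that $T_{++}^{-1}c\,T_{--}=c$ for all $c$. Thus $T_{++}=T_{--}=\pm1$. At $t=2$ the same argument applies, with $\Psi_5$ in place of $\Psi_4$ and with $dq=-A_{-+}q+qA_{+-}$. $\Box$

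\section{Embedded Bonnet tori}

\subsection{Notion of admissible curves}

\begin{dfn}[Admissible curve]
Let $\gamma$ be a closed curve on the two-sphere of radius $1/2$, with arclength $x$, length $X$ and geodesic curvature $k$. It is called {\em $\delta$-admissible}, if $|X-\pi|<\delta$, $\int_0^Xk\,dx=0$, and $k$ extends holomorphically to the strip $|\im x|<1$ with $\|k\|:=\sup|k|<\delta$.
\end{dfn}

Throughout this section $\delta$ is sufficiently small, and the constants in $O(\cdot)$ are absolute. To an admissible curve we attach the matrix $U_0=(ke_3+e_4)\wedge e_1$. It acts only on the components $1,3,4$, and the equation $n'=U_0n$ reads
\begin{equation}\label{eq:curve}
n_1'=-kn_3+\lambda n_4,\qquad n_3'=kn_1,\qquad n_4'=n_1,\qquad\text{where }\lambda=t-2.
\end{equation}
At $t=-2$ these are the Frenet equations of $\gamma$. Indeed, they are solved by the scalar products of any constant vector with $\gamma'$, $2\gamma'\times\gamma$ and $\gamma$. Since $\gamma$ is closed, {\em all solutions of (\ref{eq:curve}) at $t=-2$ are $X$-periodic}.

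\begin{lem}[Periodic eigenvector]\label{lem:n}
System (\ref{eq:curve}) has an $X$-periodic solution $n=n_1e_1+n_3e_3+n_4e_4$ with $\langle n,n\rangle=1$, which is holomorphic for $|\im x|<1/4$, $\re t>-1$, is real for real $x,t$, and satisfies
\begin{equation}\label{eq:n}
n=e_3+O\Big(\frac{\|k\|}{1+|t|}\Big),\qquad Gn=e_3-ke_4+O\Big(\frac{\|k\|}{1+|t|}\Big).
\end{equation}
\end{lem}
{\bf Proof.} The function $\theta=\int_0^xk$ is periodic. Substitute
\[
n_1=\xi\cos\theta-\eta\sin\theta,\qquad n_3=\xi\sin\theta+\eta\cos\theta,\qquad n_4=\zeta/\cos\theta,
\]
with $\eta=(1-\xi^2+\lambda n_4^2)^{1/2}$. Then $\langle n,n\rangle=1$, and (\ref{eq:curve}) becomes
\begin{equation}\label{eq:xi}
\xi'=\lambda\zeta,\qquad \zeta'=\xi-F,\qquad F=\xi\sin^2\theta+\eta\sin\theta\cos\theta+k\zeta\tan\theta,
\end{equation}
together with $\eta'=-\lambda n_4\sin\theta$. The last equation follows from (\ref{eq:xi}) by differentiating $\eta^2$.

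Put $\omega_j=2\pi j/X$. We work in the Banach algebra of periodic functions with the norm $|F|_*=\sum|\hat F_j|e^{|\omega_j|/2}$, in which $k$ and $\theta$ are $O(\|k\|)$. For a given $F$, the two linear equations in (\ref{eq:xi}) are solved by $\hat\xi_0=\hat F_0$, $\hat\zeta_0=0$ and
\[
\hat\xi_j=\frac{\lambda}{\lambda+\omega_j^2}\,\hat F_j,\qquad \hat\zeta_j=\frac{i\omega_j}{\lambda+\omega_j^2}\,\hat F_j\qquad(j\ne0).
\]
Since $\re\lambda>-3$ and $\omega_j^2\ge7/2$, the denominators are bounded below in modulus by a constant times $1+|\lambda|+\omega_j^2$. Therefore
\[
|\xi|_*+(1+|\lambda|)^{1/2}|\zeta|_*=O(|F|_*).
\]
Use the left-hand side as the norm of $(\xi,\zeta)$. On the ball of radius $1/4$ in this norm, $F$ and its Lipschitz constant are $O(\|k\|)$, uniformly in $t$. The contraction principle gives a solution of norm $O(\|k\|)$. It is holomorphic in $t$ and real for real $x,t$, because the iterates starting from zero are.

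So $n_1$, $n_3-1$ and $n_4$ are $O(\|k\|)$ for $|\im x|\le1/2$. We now apply Cauchy estimates in $x$, shrinking the strip slightly each time. The identity $\lambda n_4=n_1'+kn_3$ gives $n_4=O(\|k\|/(1+|t|))$. The same bound follows in turn for $n_1=n_4'$, for $n_3^2-1=\lambda n_4^2-n_1^2$, and for $\lambda n_4-k=n_1'+k(n_3-1)$. This is (\ref{eq:n}). $\Box$
\smallskip

Let $\sigma_v=\Id-2vv^TG/\langle v,v\rangle$ be the reflection in a vector $v$, and set $P=\sigma_{n+e_3}\sigma_{e_3}$. The matrix $P(x,t)$ is orthogonal, has determinant one, acts only on the components $1,3,4$, and sends $e_3$ to $n$. By (\ref{eq:n}),
\begin{equation}\label{eq:P}
P^{\pm1}=\Id\pm k\,e_3e_4^T+O\Big(\frac{\|k\|}{1+|t|}\Big).
\end{equation}
The matrix $D=P^{-1}U_0P-P^{-1}P_x$ is skew and annihilates $e_2,e_3,e_5$. Hence it is a scalar multiple of $e_4\wedge e_1$, first for $t\ne2$ and then for $t=2$ by continuity. Both $P$ and $D$ are holomorphic for $\re t>-1$.

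Take a second admissible curve, with arclength $y$, length $Y$ and curvature $l$, and put $V_0=(le_3+e_5)\wedge e_2$. The substitution $e_1\leftrightarrow e_2$, $e_4\leftrightarrow e_5$, $t\mapsto-t$ gives a matrix $Q(y,t)$, holomorphic for $\re t<1$, with
\begin{equation}\label{eq:Q}
Q^{\pm1}=\Id\pm l\,e_3e_5^T+O\Big(\frac{\|l\|}{1+|t|}\Big),
\end{equation}
such that $E=Q^{-1}V_0Q-Q^{-1}Q_y$ is a scalar multiple of $e_5\wedge e_2$.

Write gauge transformations as
\[
W\cdot(U,V)=(WUW^{-1}+W_xW^{-1},\ WVW^{-1}+W_yW^{-1}).
\]
Matrices acting on disjoint sets of components commute. So the pair $(D,E)$ has zero curvature, and
\begin{equation}\label{eq:models}
P\cdot(D,E)=(U_0,E),\qquad Q\cdot(D,E)=(D,V_0).
\end{equation}
The pair $(U_0,E)$ is holomorphic in the left half of the $t$-plane, and the pair $(D,V_0)$ in the right half. We are going to glue them.

\subsection{Superposition of two curves}

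\begin{thm}[Nonlinear superposition]\label{th:super}
For any two $\delta$-admissible curves, eqs.\ (\ref{eq:Cod}), (\ref{eq:Gauss}) have a real solution which satisfies the hypotheses of Lemma \ref{lem:closing} and is holomorphic for $|\im x|,|\im y|<1/4$. In this domain,
\begin{equation}\label{eq:est}
u,\quad a-k(x),\quad b-l(y)\ =\ O(\|k\|\,\|l\|).
\end{equation}
\end{thm}
{\bf Proof.} {\em Factorization.} Let $\cH$ be the Sobolev space $H^1(i\R)$ of matrix-valued functions of $t$. It is a Banach algebra, and the Fourier transform splits it into closed subalgebras, $\cH=\cH_+\oplus\cH_-$, with bounded projections $\Pi_\pm$. The elements of $\cH_\pm$ extend continuously to the half-plane $\pm\re t\ge0$, are holomorphic in its interior, and tend to zero at infinity.

Consider $K=PQP^{-1}Q^{-1}$. We have $K-\Id=[P-\Id,Q-\Id]P^{-1}Q^{-1}$, and the leading terms in (\ref{eq:P}), (\ref{eq:Q}) commute. Hence
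\[
Z:=K-\Id=O\big(\|k\|\,\|l\|/(1+|t|)\big)\qquad\text{for }|\re t|<1.
\]
By Cauchy estimates in $t$, $Z$ is a holomorphic function of $(x,y)$ with values in $\cH$, of norm $O(\|k\|\,\|l\|)$. The equation $Z_++\Pi_+(Z_+Z)=-\Pi_+Z$ has a unique solution $Z_+\in\cH_+$, given by a Neumann series. Put $L_+=\Id+Z_+$ and $L_-=L_+K$. Then $L_\pm-\Id\in\cH_\pm$ have norm $O(\|k\|\,\|l\|)$, and
\begin{equation}\label{eq:fact}
L_+PQ=L_-QP\qquad\text{on }i\R.
\end{equation}
The factors $L_\pm$ are holomorphic in $(x,y)$. By uniqueness they have the periods $(X,0)$, $(0,Y)$, and they are real for real $x,y,t$. Since $\det K=1$, the functions $\det L_\pm$ join to an entire function of $t$. By Liouville's theorem it equals one.
\smallskip

{\em Normalization.} Since $K$ is orthogonal, the symmetric matrices $L_\pm^{-T}GL_\pm^{-1}$ also join to an entire function $\tilde G$ of $t$. It satisfies $\tilde G-G=o(t)$. Thus $\tilde G=G+B$, where $B=O(\|k\|\,\|l\|)$ does not depend on $t$.

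Write $L_+^{-1}=\Id+Z'$. For $i,j\le3$ and $t\in i\R$ we get
\[
B_{ij}=Z'_{ij}+Z'_{ji}+O\big((1+|t|)\,|Z'|^2\big).
\]
As $Z'$ is square integrable, the right-hand side tends to zero along some sequence $t\to\infty$. So these $B_{ij}$ vanish, and we can write
\[
\tilde G=\begin{pmatrix}\Id_3&C\\C^T&C^TC+\Sigma\end{pmatrix},\qquad
\Sigma=\begin{pmatrix}\alpha-t&\beta\\\beta&\alpha'+t\end{pmatrix},
\]
with $C,\alpha,\alpha',\beta$ independent of $t$. Now $\det\Sigma=\det\tilde G=4-t^2$, whence $\alpha=\alpha'$ and $\alpha^2-\beta^2=4$. Since $\alpha$ is close to $2$, there is a function $u=O(\|k\|\,\|l\|)$ with $\alpha=2\cosh2u$ and $\beta=2\sinh2u$. This means that $\tilde G=h^TGh$, where
\[
h=\begin{pmatrix}\Id_3&C\\0&h_0\end{pmatrix},\qquad
h_0=\begin{pmatrix}\cosh u&\sinh u\\\sinh u&\cosh u\end{pmatrix}.
\]
Consequently the matrices
\[
W_+=hL_+P\quad(\re t\ge0),\qquad W_-=hL_-Q\quad(\re t\le0)
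\]
are orthogonal. They are periodic in $x,y$. They, their inverses and their derivatives in $x,y$ are bounded in $t$.
\smallskip

{\em The linear system.} By (\ref{eq:fact}), $W_+Q=W_-P$ on $i\R$. In view of (\ref{eq:models}), the formulas
\begin{equation}\label{eq:UV}
(U,V)=W_+\cdot(D,V_0)\quad(\re t\ge0),\qquad (U,V)=W_-\cdot(U_0,E)\quad(\re t\le0)
\end{equation}
agree there. They define skew matrices $U,V$ with zero curvature, which are entire in $t$ and grow at most linearly.

We claim that $U=v_1\wedge e_1$ with $v_1=h(ke_3+e_4)$. On $i\R$ we have
\[
U=W_-(ke_3+e_4)\wedge W_-e_1+(W_-)_xW_-^{-1}.
\]
As $t\to\infty$, the matrix $W_-$ tends to $h(\Id+le_3e_5^T)$, and $(W_-)_xW_-^{-1}$ tends to $h_xh^{-1}$. So the difference $U'=U-v_1\wedge e_1$ is $o(t)$ on $i\R$, and therefore does not depend on $t$. If $z$ lies in the span of $e_1,e_2,e_3$, then $Gz=z$ and $hz=z$. Hence $U'z\to0$, that is, $U'z=0$. Being skew, $U'$ thus reduces to a $2\times2$ block, which is skew with respect to both ${\rm diag}(1,1)$ and ${\rm diag}(-1,1)$. Such a block vanishes, and the claim follows.

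In the same way, the first formula in (\ref{eq:UV}) gives $V=v_2\wedge e_2$ with $v_2=h(le_3+e_5)$. The $e_1$-component of $v_1$ and the $e_2$-component of $v_2$ may be dropped. Then $v_1,v_2$ have the form (\ref{eq:v}), with $a=k+C_{31}$ and $b=l+C_{32}$. Lemma \ref{lem:Lax} shows that $(u,a,b)$ solves (\ref{eq:Cod}), (\ref{eq:Gauss}), and (\ref{eq:est}) holds.
\smallskip

{\em Closing.} At $t=-2$ the solutions of (\ref{eq:lin}) are $W_-\Psi^0$, where $\Psi^0$ solves the system with the matrices $(U_0,E)$. Here the image of $E$ lies in the span of $e_5$. So $\Psi^0_2$ is constant, while $(\Psi^0_1,\Psi^0_3,\Psi^0_4)$ is independent of $y$ and solves the Frenet equations of the first curve. Thus $\Psi^0$ is periodic modulo $e_5$. The periodic matrix $W_-$ is orthogonal, so it preserves the kernel of $G$, which is spanned by $e_5$. Hence $W_-\Psi^0$ is periodic modulo $e_5$ as well. At $t=2$ one uses $W_+$ and the second curve. $\Box$

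\begin{thm}[Embedded tori from two curves]\label{th:tori}
There is $\delta>0$ with the following property. Given two $\delta$-admissible curves, let $\Gamma$ be the lattice spanned by $(X,Y)$ and $(X,-Y)$. Then there are real analytic embeddings $f_\pm:\R^2/\Gamma\to S^3$ with the fundamental forms (\ref{eq:forms}) and with the common mean curvature
\begin{equation}\label{eq:H}
H=\tfrac12\big(k(x)+l(y)\big)+O(\|k\|\,\|l\|).
\end{equation}
They form a Bonnet pair whenever $H$ is not constant.
\end{thm}
{\bf Proof.} Apply Lemma \ref{lem:frames} to the solution of Theorem \ref{th:super}. By Lemma \ref{lem:closing}, the periods $(X,0)$ and $(0,Y)$ multiply the frames by signs. By (\ref{eq:est}), the forms $A_{\mu\nu}$ are $O(\delta)$-close to those of the zero solution, and $X,Y$ are close to $\pi$. So the signs are the same as for the zero solution, and
\[
f_\pm(x+X,y)=f_\pm(x,y+Y)=-f_\pm(x,y).
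\]
Thus $f_\pm$ descend to $\R^2/\Gamma$. After rescaling the periods to $\pi$, they are $O(\delta)$-close in $C^1$ to the Clifford embeddings, and hence are embeddings. Formula (\ref{eq:H}) follows from (\ref{eq:est}). $\Box$
\smallskip

{\bf Remark.} If the second curve is a great circle, then $u=b=0$ and $a=k$. The surfaces are Hopf tori \cite{P}, and the pair is of the helicoidal type of \cite{Sp}. The new examples arise when neither curve is a great circle.

\subsection{Non-congruence of the images}

Let $\kappa_1,\kappa_2$ be real trigonometric polynomials without harmonics of order $0$ and $1$, and put $H_0(\varphi,\psi)=\kappa_1(\varphi)+\kappa_2(\psi)$. Consider the maps $\tau$ of $(\R/2\pi\Z)^2$ which are composed of a signed permutation of the coordinates and a translation. We call $H_0$ {\em asymmetric}, if $H_0\circ\tau=\pm H_0$ is possible only with the plus sign and with $\tau$ a translation.

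An example is $\kappa_1=\cos2\varphi+\cos(3\varphi+1)$, $\kappa_2=2\kappa_1$. The amplitudes exclude exchanging the coordinates. An identity $\kappa_1(c-\varphi)=\pm\kappa_1(\varphi)$ would require $2c,\,3c+2\in\pi\Z$, hence $4\in\pi\Z$. An identity $\kappa_1(\varphi+c)=-\kappa_1(\varphi)$ would require $2c\equiv3c\equiv\pi$ modulo $2\pi$, which is also impossible.

\begin{thm}[Embedded Bonnet tori of different shapes]\label{th:images}
For every asymmetric $H_0$ and every sufficiently small $\varepsilon>0$, there is a real analytic embedded Bonnet pair of tori $f_\pm$ in $S^3$ with
\begin{equation}\label{eq:H0}
H=\varepsilon H_0(2\pi x/X,\,2\pi y/Y)+O(\varepsilon^2),
\end{equation}
such that no isometry of $S^3$ maps the image of $f_+$ onto the image of $f_-$. Both images tend to a Clifford torus as $\varepsilon\to0$.
\end{thm}
{\bf Proof.} The constants in $O(\cdot)$ now depend on $H_0$. Let $w$ be a trigonometric polynomial with $w''+w=\kappa_1$. It has mean value zero. The curve
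\[
\gamma(\varphi)=\tfrac12\Big(\sqrt{1-\varepsilon^2w^2}\,\cos\varphi,\ \sqrt{1-\varepsilon^2w^2}\,\sin\varphi,\ \varepsilon w\Big)
\]
therefore bisects the area of the sphere, and $\int k\,dx=0$ by the Gauss--Bonnet theorem. It is an analytic perturbation of the equator, with $X=\pi+O(\varepsilon^2)$ and $k=2\varepsilon\kappa_1(2\pi x/X)+O(\varepsilon^2)$ for $|\im x|<1$. So it is admissible for small $\varepsilon$. Construct the second curve from $\kappa_2$ in the same way. Theorem \ref{th:tori} gives a Bonnet pair satisfying (\ref{eq:H0}).

Suppose that some $R\in O(4)$ maps the first image onto the second. Then $\tau=f_-^{-1}\circ R\circ f_+$ is an isometry of the metric $\I$, and
\begin{equation}\label{eq:tau}
\tau^*\II_-=\pm\II_+,\qquad H\circ\tau=\pm H,
\end{equation}
with the same sign. Being conformal or anticonformal, $\tau$ lifts to a Euclidean isometry of the $(x,y)$-plane. Its linear part permutes the four shortest vectors $(\pm X,\pm Y)$ of $\Gamma$, and hence also the vectors $(\pm2X,0)$, $(0,\pm2Y)$. So in the coordinates $\varphi=2\pi x/X$, $\psi=2\pi y/Y$ the map $\tau$ is a signed permutation followed by a translation.

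If such maps exist for a sequence $\varepsilon\to0$, we pass to a subsequence along which the sign and the signed permutation are fixed and the translations converge. By (\ref{eq:H0}) and asymmetry, the sign is plus and the maps $\tau$ are translations. But then the coefficient of $dx\,dy$ is $-2$ in $\tau^*\II_-$ and $2$ in $\II_+$. This contradicts (\ref{eq:tau}). $\Box$

\section{Embedded Bonnet pairs of higher genus}\label{sect:genus}

\subsection{Lawson surfaces}

Fix $g\ge2$ and put $m=g+1$. We use the following facts about the Lawson surface $M=\xi_{g,1}\subset S^3$, see \cite{L,KW}. It is an embedded minimal surface of genus $g$, tiled by $4m$ congruent discs. One of them, $\Omega$, spans a geodesic quadrilateral $p_0q_0p_1q_1$. The points $p_0,p_1$ lie on a great circle at distance $\pi/2$, and $q_0,q_1$ lie on the polar circle at distance $\pi/m$. The angles of $\Omega$ are $\pi/m$ at $p_0,p_1$ and $\pi/2$ at $q_0,q_1$. The half-turns about the four edges preserve $M$, and they generate the tiling. The two reflections of $S^3$ which preserve the quadrilateral also preserve $\Omega$ and $M$. Let $\hat\cG$ be the group generated by these half-turns and reflections.

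Denote by $\I_0,\II_0$ the fundamental forms of $M$, by $\pm\kappa$ its principal curvatures, and by $J=\Delta_0+2+2\kappa^2$ its Jacobi operator.

\begin{thm}[Kapouleas--Wiygul \cite{KW}]\label{th:KW}
The kernel of $J$ has dimension six. It consists of the normal components of Killing fields of $S^3$.
\end{thm}

The Hopf differential of $M$ is holomorphic and has $4g-4$ zeros. It vanishes to order at least $m-2$ at each of the four vertices of type $p$, since $m$ great circles contained in $M$ meet there. So it has no other zeros. In the flat metric which it defines, $\Omega$ is a rectangle, and by symmetry a square. Thus we can identify $\Omega$ with $[0,\ell]^2$ so that $p_0=(0,0)$, $p_1=(\ell,\ell)$ and
\[
\I_0=e^{2u_0}(dx^2+dy^2),\qquad \II_0=2\,dx\,dy.
\]
The function $u_0$ is singular only at $p_0,p_1$. The half-turns act as reflections in the sides of the square, and they reverse the sign of $\II_0$. The two reflections of $S^3$ act as reflections in the diagonals, and they preserve $\II_0$.

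The diagonals of all tiles cut $M$ into quadrilaterals. Let $\Theta$ be the one which contains the edge $p_0q_0$. Its angle at $p_0$ is $\pi/m$, and its other angles are right. The half-turn $\rho$ about $p_0q_0$ preserves $\Theta$ and exchanges its two pairs of opposite sides.

The sides of $\Theta$ lie in four mirrors of $M$. The two distinct mirrors at $p_0$ contain the circle through $p_0,p_1$, and the two at $q_0$ contain the polar circle. Hence the four normals of the mirrors are linearly independent, and the mirrors of opposite sides are orthogonal. Let $\cG\subset\hat\cG$ be generated by the reflections in these four mirrors.

\begin{lem}[No symmetric Jacobi fields]\label{lem:Jacobi}
A $\cG$-invariant function in the kernel of $J$ vanishes.
\end{lem}
{\bf Proof.} By Theorem \ref{th:KW} it is the normal component of a Killing field. Since $\cG$ preserves the normal of $M$, we may average this field over $\cG$. The resulting antisymmetric $4\times4$ matrix commutes with the four reflections. So it has four independent real eigenvectors, and is zero. $\Box$

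\subsection{Solution of the Gauss--Codazzi equations}

Fix a two-dimensional space $\cD$ of smooth functions $d$ on $\R$ which are supported in $[\ell/3,2\ell/3]$ and satisfy $d(\ell-x)=d(x)$. We look for fundamental forms
\begin{equation}\label{eq:ansatz}
\I=e^{2v}\I_0,\qquad \II_\pm=\beta\pm s\,\II_0,
\end{equation}
where $v$ and $\beta$ are $\hat\cG$-invariant, and $\beta=e^u(a\,dx^2+b\,dy^2)$ on $\Omega$ with $u=u_0+v$. On $\Omega$ this is the form (\ref{eq:forms}).

\begin{lem}[Codazzi equations]\label{lem:Cod}
Let $v\in C^r(M)$ be $\hat\cG$-invariant, $r\ge2$, and let $d\in\cD$. There is a $\hat\cG$-invariant tensor $\beta=\beta(v,d)$ of class $C^r$ and of the above form, which vanishes near the umbilics of $M$, satisfies (\ref{eq:Cod}), and has $a(x,x)=b(x,x)=d(x)$. It is linear in $d$, and $\beta$ is smooth as a map $C^2\times\cD\to C^1$.
\end{lem}
{\bf Proof.} Extend $u$ to the plane by reflections in the sides of the square. Multiply it by a symmetric cutoff function which vanishes near the images of $p_0,p_1$ and equals one at distance more than $\ell/6$ from them. Denote the resulting $C^r$ function again by $u$. The Cauchy problem for (\ref{eq:Cod}) on the diagonal is the Volterra system
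\[
a(x,y)=d(x)+\int_x^y(u_yb)(x,y')\,dy',\qquad b(x,y)=d(y)+\int_y^x(u_xa)(x',y)\,dx'.
\]
Successive approximations give a unique continuous solution, which is of class $C^{r-1}$ and depends on $(v,d)$ as stated. No derivative is in fact lost. The functions $\tilde a=a_x-u_xb$ and $\tilde b=b_y-u_ya$ satisfy
\[
\tilde a_y=-u_x\tilde b,\qquad \tilde b_x=-u_y\tilde a,
\]
with the $C^{r-1}$ Cauchy data $\tilde a=\tilde b=d'-(u_x+u_y)d$. So they are of class $C^{r-1}$, and $a,b$ are of class $C^r$.

The solution at $(x,y)$ depends only on the values of $d$ between $x$ and $y$. Hence it vanishes for $x,y\le\ell/3$ and for $x,y\ge2\ell/3$. In particular, the cutoff has no effect on the equations near $\Omega$. By uniqueness, $\beta$ is invariant under the reflections in both diagonals.

In the strip $|y|<\ell/3$, both $(a,b)(x,y)$ and $(a,b)(x,-y)$ solve (\ref{eq:Cod}). They have the same values of $a$ on $y=0$, and $b=0$ on $x=0$. This Goursat problem is again a Volterra system, so the two solutions coincide. Thus $a,b$ are even across the side $y=0$, and by symmetry across the other three sides. Therefore $\beta|_\Omega$ extends by $\hat\cG$ to a $C^r$ tensor on $M$. $\Box$

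\begin{lem}[Gauss equation]\label{lem:Gauss}
For $(s,d)$ near $(1,0)$ there is a $\hat\cG$-invariant function $v=v(s,d)\in C^\infty(M)$ such that the forms (\ref{eq:ansatz}) satisfy the Gauss--Codazzi equations. It depends smoothly on $(s,d)$ in $C^{2,\alpha}$, and $v(1,0)=0$, $v(s,-d)=v(s,d)$.
\end{lem}
{\bf Proof.} The Codazzi equations hold by Lemma \ref{lem:Cod}. The curvature of $\I_0$ is $1-\kappa^2$. So the Gauss equation, for either sign, reads
\[
\Delta_0v+e^{2v}-1+\kappa^2+e^{-2v}\big(\det\beta(v,d)-s^2\kappa^2\big)=0,
\]
where the determinant refers to $\I_0$. Fix $0<\alpha<1$. The left-hand side is a smooth map from $\hat\cG$-invariant $C^{2,\alpha}$ functions to $\hat\cG$-invariant $C^\alpha$ functions. It vanishes at $(v,s,d)=(0,1,0)$, and its derivative in $v$ there is $J$. By Lemma \ref{lem:Jacobi} and the Fredholm alternative, $J$ is invertible on these spaces.

The implicit function theorem gives $v(s,d)$. It is even in $d$ because the equation is. If $v\in C^r$, then $\beta\in C^r$, and Schauder estimates give $v\in C^{r+1}$. So $v$ is smooth. $\Box$

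\subsection{Closing conditions}

Let $F=F_{s,d}:\tilde M\to S^3$ be the immersion of the universal cover with the fundamental forms $\I$, $\II_+$, normalized by its frame at a base point so that $F_{1,0}$ covers $M$. It depends smoothly on $(s,d)$ in the $C^2$ topology on compact sets.

Fix a lift of $\Theta$, and let $r_1,\dots,r_4$ be the reflections of $\tilde M$ in its sides, in cyclic order. The group which they generate is transitive on the lifted quadrilaterals. It contains the deck transformations, because the only non-trivial symmetry of $\Theta$ is $\rho$, and $\rho$ does not preserve $\II_0$.

Each $r_j$ preserves $\I$ and $\II_+$. Hence $F\circ r_j=R_j\circ F$ for an $R_j\in O(4)$ which preserves the normal of $F$. Evaluating on the $j$-th side shows that $R_j$ is the reflection in the inner unit conormal $\nu_j\in\R^4$ of this side, which is therefore constant along it. The products $\langle\nu_j,\nu_{j+1}\rangle$ (now Euclidean) are determined by the angles of $\Theta$, so they do not depend on $(s,d)$. The remaining products,
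\[
c_1(s,d)=\langle\nu_1,\nu_3\rangle,\qquad c_2(s,d)=\langle\nu_2,\nu_4\rangle,
\]
are smooth functions which vanish at $(1,0)$.

\begin{lem}[Periods]\label{lem:periods}
For $(s,d)$ near $(1,0)$ the following holds.

1) If $c_1=c_2=0$, then $F$ descends to an embedding of $M$.

2) $c_2(s,d)=c_1(s,-d)$.

3) $\partial_sc_1(1,0)\ne0$.
\end{lem}
{\bf Proof.} 1) The vectors $\nu_j$ have the same Gram matrix as for the Lawson surface. So the reflections $R_j$ are simultaneously conjugate to those of the Lawson surface, and every word which represents a deck transformation gives the identity. The resulting map of $M$ is $C^1$-close to the inclusion.

2) We have $\rho^*\I=\I$ and $\rho^*\II_+=\II_-$. On the other hand, replacing $d$ by $-d$ preserves $\I$ and turns $\II_+$ into $-\II_-$. Thus $F_{s,-d}$ is congruent to $F_{s,d}\circ\rho$, where $\rho$ is lifted so as to preserve the chosen quadrilateral. This lift exchanges the two pairs of opposite sides.

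3) Put $d=0$, so that all $F_{s,0}$ are minimal and $c_1=c_2$. Let a dot denote $\partial_s$ at $s=1$, and suppose that $\dot c_1=0$. Then the Gram matrix of the basis $\nu_1,\dots,\nu_4$ is stationary. After composing $F_{s,0}$ with a smooth family of rotations, we may assume that $\dot\nu_j=0$ for all $j$. Then $\dot F\circ r_j=R_j\dot F$, so $\dot F$ descends to a $\cG$-equivariant vector field along $M$.

Its normal component is a $\cG$-invariant Jacobi field, which vanishes by Lemma \ref{lem:Jacobi}. So $\dot F$ is tangent to $M$. It is a conformal vector field, since $\dot\I=2\dot v\,\I_0$. As $g\ge2$, it follows that $\dot F=0$. This contradicts $\dot\II_+=\II_0\ne0$. $\Box$

\begin{thm}[Embedded Bonnet pairs of higher genus]\label{th:genus}
For every $g\ge2$ there are smooth embedded Bonnet pairs $f_\pm:M\to S^3$ of genus $g$, with $f_+$ arbitrarily $C^2$-close to the Lawson surface $\xi_{g,1}$.
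\end{thm}
{\bf Proof.} By part 3) of Lemma \ref{lem:periods}, the equation $c_1(s,d)=0$ defines a smooth function $s=s(d)$ near $d=0$, with $s(0)=1$. The function $s(d)-s(-d)$ is continuous and odd. Hence it has a zero on every small circle around the origin of the plane $\cD$. For such a $d\ne0$ and for $s=s(d)=s(-d)$, part 2) gives $c_1=c_2=0$. By part 1), $f_+=F_{s,d}$ is an embedding of $M$.

Let $f_-$ be the embedding $f_+\circ\rho$, followed by a reflection of $S^3$. The reflection compensates for the fact that $\rho$ reverses the orientation of $M$, so $f_-$ has the fundamental forms $\rho^*\I=\I$ and $\rho^*\II_+=\II_-$. The common mean curvature of $f_\pm$ equals $e^{-u}d$ on the diagonal $p_0p_1$ and vanishes near $p_0$, so it is not constant. In particular $\II_-\ne\pm\II_+$, and the two embeddings are not congruent. $\Box$

\end{document}
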